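# Approximate pure Nash equilibria in polynomial congestion games are PLS-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for an absolute constant $\gamma>0$ and every $d\ge1$, finding a $2^{\gamma d}$-approximate pure Nash equilibrium is PLS-complete in congestion games whose latencies are polynomials of degree $d$ with nonnegative coefficients. This holds even for network games. In particular, linear congestion games have no polynomial-time approximation scheme unless all of PLS is solvable in polynomial time. We also prove constant inapproximability for cut games and fair cost-sharing games. The main tool is a gadget that carries an NP witness from players with exponentially small costs to players with large costs. It uses probabilistically checkable proofs that the players repair along the way.

## 1. Introduction

In a congestion game, each player chooses a set of resources from a given family and pays the sum of their latencies. The latency of a resource depends on its number of users. In a network game, a player's strategies are the paths from its source to its sink. A profile is an *$\alpha$-PNE* if no player can lower its cost by a factor greater than $\alpha$ by deviating. A game has *degree $d$* if its latencies are polynomials of degree at most $d$ with nonnegative coefficients.

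### Previous results

Finding an exact PNE is PLS-complete [FPT04], even in linear network games [ARV08]. Skopalik and Vöcking [SV08] proved PLS-completeness for every constant $\alpha$ when arbitrary nondecreasing latencies are allowed. Their theorem does not cover games of bounded degree, for which Caragiannis, Fanelli, Gravin and Skopalik [CFGS11] compute a $d^{O(d)}$-PNE in polynomial time. The best known factor for linear games is $1.61+\varepsilon$, due to Skopalik and Ravindran Vijayalakshmi [SR20].

Giannakopoulos [G24] gave an FPTAS under smoothed analysis. He notes that no hardness of approximation is known for polynomial games, and calls the resulting gap "one of the most important remaining open problems in the field". To our knowledge, even a worst-case FPTAS had not been ruled out. The recent CLS-completeness theorem of Anagnostides, Panageas and Yan [APY26] concerns mixed equilibria.

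The situation is similar for *cut games*. Here each vertex of a graph with nonnegative edge weights chooses a side, and earns the weight of its cut edges. Exact equilibria are PLS-complete [SY91]. Bhalgat, Chakraborty and Khanna [BCK10] achieved factor $3+\varepsilon$. Caragiannis and Jiang [CJ23] achieved $2.7371$ and posed inapproximability as an open problem.

### New results

**Theorem 1.** There is an absolute constant $\gamma>0$ such that, for every integer $d\ge1$ and every rational $\alpha\in[1,2^{\gamma d}]$, finding an $\alpha$-PNE of a congestion game of degree $d$ is PLS-complete. This holds for network games on directed acyclic graphs in which every latency is $a_ex^d$ with $a_e\ge0$, every player has at most five paths, and every edge is usable by at most two players.

**Theorem 2.** There is an absolute constant $\varepsilon>0$ for which the following problems are PLS-complete.

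1. Given a graph with nonnegative edge weights, find a cut in which every vertex has at least a $\frac12-\varepsilon$ fraction of its incident weight cut.
2. Find a $(1+\varepsilon)$-PNE of a cut game.
3. Find a $(1+\varepsilon)$-PNE of a fair cost-sharing game (latencies $a_e/x$), or of a linear congestion game, with two strategies per player.

If every resource has at most two possible users, then choosing each player's cheapest strategy in the empty game gives a $2^d$-PNE. For these games, Theorem 1 therefore determines the threshold of tractability as $2^{\Theta(d)}$. For general games of degree $d$, a factor $\log d$ in the exponent remains between our bound and [CFGS11]. We do not close that gap, and we do not optimize $\gamma$ or $\varepsilon$.

The hardness also survives relative noise. If every coefficient is multiplied by a factor in $[1,\lambda]$, then a $\lambda$-PNE of the new game is a $\lambda^2$-PNE of the old one. So the smoothed FPTAS of [G24], which uses additive noise, has no analogue for relative noise unless PLS has randomized polynomial-time algorithms.

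### The idea

Games can evaluate circuits by using geometrically decreasing weights [SY91, SV08]. A PLS reduction must then return the result from the light players to the heavy ones. With polynomial latencies, a heavy player in an approximate equilibrium can ignore a much lighter one.

We move the result upward through a chain of stages, each a constant factor heavier than the last. A stage holds a probabilistically checkable proof (PCP) and has a switch. When the switch is off, weak signals suffice to write a proof into the stage. A correct proof forces the switch on. When the switch is on, the proof is almost correct and can be read by heavier players.

Each stage can introduce errors, so the proof must be repaired between stages. The repair may lose only a constant factor in weight. We achieve this by using smaller copies of the same chain to perform local decoding, in the spirit of proof composition [AS98].

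## 2. An intermediate model

Throughout, $A\ge A_0$ is an integer, where $A_0$ is a sufficiently large absolute constant. Distances between strings or functions are relative Hamming distances.

A *system* consists of *units*. Unit $i$ has a *scale* $t_i>0$ and states $0,1,\dots,k_i$, where $1\le k_i\le4$. It is *binary* if $k_i=1$. The cost of a unit is a sum of terms of three kinds, each with a weight $w>0$.

- A *private cost* on $(i,a)$ charges $w$ to $i$ when $s_i=a$.
- A *conflict* between $(i,a)$ and $(j,b)$, with $i\ne j$, charges $w$ to both units when $s_i=a$ and $s_j=b$.
- A *wire* from a binary unit $i$ to $(j,b)$, with $j\ne i$ and $b\ne0$, is *active* when $s_i=1$. An active wire charges $w$ to $j$ when $s_j=b$. It never charges $i$.

A profile $s$ is *stable* if
$$
\operatorname{cost}_i(s)\le \frac A4\bigl(\operatorname{cost}_i(a,s_{-i})+t_i\bigr) \tag{1}
$$
for every unit $i$ and every state $a$ such that exactly one of $a,s_i$ is $0$.

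The *load* on a unit is the total weight of the wires leaving it. A system is *$M$-admissible* if the following hold.

- **(S1)** The load on each unit $i$ is at most $t_i$.
- **(S2)** The terms involving $i$, including outgoing wires, have total weight at most $Mt_i$.
- **(S3)** Every conflict joins two zero states or two nonzero states.
- **(S4)** The conflicts form a forest on the pairs $(i,a)$. No component contains two states of one unit, or both ends $(i,1)$ and $(j,b)$ of a wire.

**Theorem 3.** There is an absolute constant $C$ such that, for every $A\ge A_0$, finding a stable profile of an $A^C$-admissible system is PLS-hard.

Section 3 derives Theorems 1 and 2 from Theorem 3. Sections 4–8 prove Theorem 3.

## 3. From systems to games

All the problems in Theorems 1 and 2 lie in PLS, using Rosenthal's potential [R73] or the cut weight. We prove hardness.

### Proof of Theorem 1

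Take $A=\max(A_0,\lceil16\alpha^2\rceil)$, $M=A^C$, and an $M$-admissible system.

**Removing wires.** Replace each wire of weight $w$ from $i$ to $(j,b)$ by a *buffer* unit of scale $w/2$ with two states.

- State *up* has a conflict of weight $3\alpha w$ with $(i,1)$.
- State *down* has private cost $w$ and a conflict of weight $w$ with $(j,b)$.

Write $\operatorname{cost}'$ for the new costs, and $W_i$ for the total weight of the terms that now involve $i$. Every unit satisfies $W_i\le10\alpha Mt_i$. By (S4), the conflicts still form a forest in which no component contains two states of one unit.

Suppose a profile satisfies
$$
\operatorname{cost}'_i(s)\le\alpha\operatorname{cost}'_i(a,s_{-i})+t_i\qquad\text{for all }i,a. \tag{2}
$$
The buffer of an active wire is down, because $3\alpha w>2\alpha w+w/2$. The buffer of an inactive wire is up, because $w>w/2$. So for an original unit $i$, the new cost of each state exceeds the old cost by an amount in $[0,3\alpha t_i]$, by (S1). Hence
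$$
\operatorname{cost}_i(s)\le\alpha\operatorname{cost}_i(a,s_{-i})+(3\alpha^2+1)t_i,
$$
which implies (1). It therefore suffices to enforce (2).

**The network.** Let $\eta=1/(2^d-1)$. For each conflict of weight $w$, create a directed edge with its own endpoints and latency $\eta wx^d$. It costs $\eta w$ with one user and $\eta w+w$ with two. Fix a linear order on these edges.

Each unit $i$ becomes a player with its own source and sink. For each state $(i,a)$, add private connecting edges to form a source–sink path through the conflict edges of $(i,a)$, in the fixed order. The resulting graph is acyclic. The first connecting edge has coefficient
$$
(\text{private cost of }(i,a))+\eta\bigl(W_i-\text{total weight of the conflicts at }(i,a)\bigr),
$$
and the others have coefficient zero.

Player $i$ has no other paths. Indeed, the owners of the connecting edges along any of its paths trace a walk in the conflict forest. This walk repeats no conflict. It begins and ends at states of $i$, which must be the same state. A closed walk in a forest that repeats no edge is trivial.

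The cost of player $i$ is therefore exactly $\operatorname{cost}'_i+\eta W_i$. So every $\alpha$-PNE satisfies (2), provided that
$$
10\alpha M(\alpha-1)\le2^d-1. \tag{3}
$$
There is an absolute constant $C_1\ge1$ with $10\alpha M\le(2\alpha)^{C_1}$. Put $\gamma=2^{-C_1-2}$, so that $(C_1+1)\gamma\le\frac12$. If $\alpha\le2^{\gamma d}$, then $\alpha-1\le\gamma d\,2^{\gamma d}$. The left side of (3) is then at most
$$
2^{C_1}\gamma d\,2^{(C_1+1)\gamma d}\le\tfrac14d\,2^{d/2}\le2^{d-1}\le2^d-1.\qquad\blacksquare
$$

### Proof of Theorem 2

Take $A=A_0$, $M=A^C$ and $\varepsilon=1/(36M)$. Turn each wire from $i$ to $(j,b)$ into a conflict between $(i,1)$ and $(j,b)$. This preserves (S3) and raises each cost of $i$ by at most $t_i$.

The total weight $\Phi$ of the terms being paid, each counted once, is now an exact potential. A profile is stable in the original system if no move of any unit $i$ to or from state $0$ lowers $\Phi$ by more than $t_i$.

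**Binary encoding.** Introduce a Boolean variable $v_{i,a}$ for each nonzero state. Write $\Phi$ as a quadratic polynomial, using $1-\sum_av_{i,a}$ as the indicator of state $0$. Add the penalty
$$
\sum_i5Mt_i\sum_{a<b}v_{i,a}v_{i,b}.
$$
By (S3), all quadratic coefficients of the resulting polynomial $\Phi^*$ are nonnegative.

Since $|1-\sum_bv_{j,b}|\le3$, flipping $v_{i,a}$ changes the unpenalized part by at most $3Mt_i$. It changes $\Phi^*$ by at most $18Mt_i$. If two variables of unit $i$ equal $1$, resetting one lowers $\Phi^*$ by at least $2Mt_i$. So an assignment encodes a stable profile whenever no flip of any $v_{i,a}$ lowers $\Phi^*$ by more than $t_i$.

**The graph.** In the variables $\sigma_v=2v-1$, write
$$
\Phi^*=\text{const}+\sum_{\{v,v'\}}J_{vv'}\sigma_v\sigma_{v'}+\sum_vh_v\sigma_v,\qquad J_{vv'}\ge0.
$$
Create edges of weight $J_{vv'}$ and two extra vertices $\oplus,\ominus$. Join $v$ with weight $|h_v|$ to $\oplus$ if $h_v>0$, and to $\ominus$ otherwise. The weighted degree of $v=v_{i,a}$ is half the largest change caused by flipping it, so $\deg v\le9Mt_i$. Finally, join $\oplus$ to $\ominus$ with three times the total weight of all other edges.

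A cut as in part 1 separates $\oplus$ from $\ominus$. Name their sides $+1$ and $-1$. Flipping $v=v_{i,a}$ then lowers $\Phi^*$ by
$$
2\bigl(\operatorname{uncut}(v)-\operatorname{cut}(v)\bigr)\le4\varepsilon\deg v\le t_i.
$$
This proves part 1. Part 2 follows, since a $(1+\varepsilon)$-PNE of the cut game has $\operatorname{cut}(v)\ge\deg v/(2+\varepsilon)$.

For part 3, create two resources for each edge $e$, both with coefficient $w_e$. Each endpoint uses one of them, according to its side.

- For latencies $w_ex$, let the endpoints share a resource when they are on the same side. Player $v$ pays $\deg v+\operatorname{uncut}(v)$.
- For latencies $w_e/x$, let them share when they are on opposite sides. Player $v$ pays $\deg v-\operatorname{cut}(v)/2$.

In both cases, a $(1+\varepsilon)$-PNE satisfies $\operatorname{uncut}(v)-\operatorname{cut}(v)\le2\varepsilon\deg v$, which is the condition in part 1. $\blacksquare$

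## 4. Gates, circuits and evaluators

A *gadget* is a part of a system that interacts with the rest only through wires. Wires enter from its *inputs*, which are arbitrary binary units and need not be distinct. Wires leave from its *outputs*. An output has *capacity $w$* if its scale exceeds its load inside the gadget by at least $w$.

All claims about the behavior of a gadget refer to stable profiles. Multiplying all its weights and scales by one number preserves its behavior and admissibility, and rescales its input loads and output capacities.

A *gate* of scale $t$ is a binary unit with private cost $At$ on state $0$ and wires into state $1$. By (1):

- it is in state $1$ if its active incoming weight is at most $t$;
- it is in state $0$ if its active incoming weight is at least $A^2t$.

With at most two wires, each of weight $A^2t$, the gate computes NOR. This includes NOT and the constant $1$. A *threshold gate* has $r$ wires, each of weight $2A^2t/r$. It outputs $\neg b$ whenever at least a $1-1/(2A^2)$ fraction of its inputs equal $b$. Given (S1), both kinds of gate satisfy (S2) with $M=A^3$.

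All circuits below consist of NOR gates, with a separate gate for each output. The size of a circuit counts its inputs and gates.

**Lemma 4.** For any $w>0$, a circuit of size $s$ can be implemented by an $A^3$-admissible gadget with capacity $w$ at each output and total input load at most $A^{3s+3}w$.

*Proof.* Give the $j$th gate in reverse topological order scale $A^{3j}w$. Its load is at most $\sum_{j'<j}2A^{3j'+2}w\le A^{3j}w-w$. The same sum over all gates bounds the input load. $\square$

We will avoid this exponential loss when the input is protected by a code. We use the following standard fact [J72, S96]. There are a rational constant $\delta\in(0,\frac18)$ and, for every $\ell$, a code $E:\{0,1\}^\ell\to\{0,1\}^{O(\ell)}$ that can be encoded, and decoded from a $4\delta$ fraction of errors, in polynomial time. Fix this $\delta$ and $E$.

A *task* consists of a code $D\subseteq\{0,1\}^p$ and a function $f:D\to\{0,1\}$. It is given by three circuits: one for membership in $D$, one for $f$, and a decoder. The decoder maps every string within distance $\delta$ of a codeword to that codeword. The *size* of the task is the total size of these circuits.

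A *$(\kappa,L)$-evaluator* for the task is an $L$-admissible gadget with these properties:

- it has $p$ inputs, each with load at most $L/p$, and one output of capacity $1$;
- it outputs $f(c)$ whenever its input is within distance $\kappa$ of $c\in D$.

We will construct evaluators for which $L$ and $1/\kappa$ are $A^{O(1)}$, independently of the task.

## 5. Repairable proofs

Let $V$ be a circuit with input $z=(c,y)$, where $c\in\{0,1\}^p$ and $y$ may be empty. A *repairable proof system* for $V$ has three components.

- A CNF formula $\Psi(x,u)$, with $x\in\{0,1\}^p$. Each clause is a nonempty set of at most four literals, at most one of which involves $x$. The clauses have positive weights $\mu$ summing to at most $1$. Those involving any given $x_i$ have total weight at most $1/p$.
- A designated list of $N$ variables of $u$, called the *table* $\pi(u)$.
- A set of *honest pairs* $(z,u)$. For each of them, $V(z)=1$ and $\Psi(c,u)$ is true.

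We require the following properties, where $K$ is an absolute constant.

**(P1) Completeness.** A given circuit maps every accepted $z$ to an honest pair $(z,u)$.

**(P2) Soundness.** If $(x,u')$ violates clauses of total weight at most $\beta\le1/K$, then some honest pair $(z,u)$ satisfies
$$
\operatorname{dist}(\pi(u'),\pi(u))\le K\beta,\qquad\operatorname{dist}(x,c)\le K\beta.
$$

**(P3) Repair.** For every literal $\ell$ on the coordinates of $(z,u)$, there is a list of *views*. These are sequences $Q$ of table positions, all of the same length, each with a task $(D_Q,f_Q)$. A random entry of a random view is uniform over the table. For every honest pair, $\pi(u)|_Q\in D_Q$, and $f_Q(\pi(u)|_Q)$ is the value of $\ell$.

The *size* of the proof system is the length of its full description. Its *locality* is the largest size of its tasks.

We construct two such systems from standard PCP ingredients: the long code [BGS98], low-degree extensions and curves [ALMSS98], and vanishing tests by polynomial division [BS08]. We use three published results.

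**Linearity test** [BLR93, BCHKS96]. If $u:\mathbb F_2^k\to\mathbb F_2$ violates $u(r)+u(r')=u(r+r')$ with probability $\theta$, then $u$ is within distance $\theta$ of a linear function.

**Low-degree test** [FS95]. Let $|\mathbb F|/\Delta$ exceed a suitable absolute constant, and let $f:\mathbb F^k\to\mathbb F$. Suppose the restriction of $f$ to a random line $e\mapsto\xi+e\xi'$ has expected distance at most $\theta\le1/10$ from the polynomials of degree at most $\Delta$. Then $f$ is within distance $2\theta$ of a polynomial of total degree at most $\Delta$.

This extends to vector-valued $f$, with $4\theta$ in place of $2\theta$. For each linear functional $\lambda$, the function $\lambda f$ is within $2\theta$ of a unique polynomial $P_\lambda$. Distinct polynomials have distance at least $1-\Delta/|\mathbb F|>6\theta$, so $P_\lambda$ is linear in $\lambda$. Thus $P_\lambda=\lambda P$ for a polynomial map $P$. Averaging over $\lambda$ gives $(1-1/|\mathbb F|)\operatorname{dist}(f,P)\le2\theta$.

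**Assignment testers** [D07; see also GM07, DGG19]. There are a constant $\rho>0$ and a polynomial-time algorithm with the following property. Given a circuit recognizing a nonempty set $S$ of strings, it outputs a 3-CNF $\psi(w,v)$ and a prover circuit $\Pi$. If $w\in S$, then $\psi(w,\Pi(w))$ is true. Every $(w,v)$ violates at least a $\rho\operatorname{dist}(w,S)$ fraction of the clauses. (This is Dinur's tester with its constant-size constraints written as clauses. Its completeness proof is constructive and gives $\Pi$.)

**Lemma 5.** A circuit of size $n$ has a repairable proof system of constant locality, constructible in time $2^{O(2^n)}$.

*Proof.* Let $Z=V^{-1}(1)$. There is a variable $u(r)$ for every function $r:Z\to\mathbb F_2$, and all these variables form the table. The honest pairs are given by $u(r)=r(z)$ for $z\in Z$.

Regard $c_i$ as a function on $Z$. Use the following four tests, each of total weight $1/4$, with $r,r',r'',i$ uniform:
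$$
\begin{aligned}
u(r)+u(r')&=u(r+r'), & u(r+1)&=u(r)+1,\\
u(r)u(r')&=u(rr'+r'')+u(r''), & x_i&=u(r+c_i)+u(r).
\end{aligned}
$$
Write each constraint as at most 16 clauses that share its weight equally. Property (P1) is clear.

For (P2), each test fails with probability at most $\theta=64\beta$, which is small when $K$ is large. By the first test, the table is within $\theta$ of a linear function $\lambda(r)=\sum_{z\in S}r(z)$, for some $S\subseteq Z$.

If $|S|$ were even, the second test would fail with probability at least $1-2\theta$. If $|S|\ge2$, the bilinear form $\lambda(r)\lambda(r')+\lambda(rr')$ would be nonzero, as the indicators of two elements of $S$ show. It would then be nonzero on at least a quarter of all pairs, and the third test would fail with probability at least $1/4-4\theta$. Hence $S=\{z\}$. The fourth test now gives $\operatorname{dist}(x,c)\le3\theta$.

For (P3), the honest value of any literal is a function $g$ on $Z$. Use the views $(r,r+g)$ for all $r$. The task is parity on $D=\{0,1\}^2$. $\square$

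**Lemma 6.** A circuit of size $n$ has a repairable proof system of locality $(\log n)^{O(1)}$, constructible in time $n^{O(1)}$.

*Proof.* Assume that every gate has two inputs, possibly equal, and pad the circuit so that $n$ is large. Set
$$
h=\lceil\log_2n\rceil,\qquad m=\lceil\log n/\log h\rceil,\qquad\Delta=5mh,\qquad k=5\Delta+1.
$$
Let $\mathbb F$ have characteristic two and size $q\in[5k\Delta,10k\Delta)$. Then $q=(\log n)^{O(1)}$ and $q^m=n^{O(1)}$.

**Arithmetization.** Fix $H\subseteq\mathbb F$ of size $h$, and let $\zeta(e)=\prod_{e'\in H}(e-e')$. Name the nodes of $V$ by elements of $H^m$, and let $o$ be the output node. Let $\omega(X,Y,Z)$ be the polynomial of individual degrees below $h$ that, on $H^{3m}$, indicates that $Z$ is a gate with inputs $X,Y$.

Consider polynomial maps $P=(P_0,\dots,P_{4m})$ on $\mathbb F^{3m}$ of total degree at most $\Delta$, and write $a(X)=P_0(X,0,0)$. Call $P$ *valid* if, for every $\xi=(X,Y,Z)$,
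$$
\begin{aligned}
\omega(\xi)\bigl(a(Z)+(1+a(X))(1+a(Y))\bigr)&=\sum_{j=1}^{3m}\zeta(\xi_j)P_j(\xi),\\
a(X)^2+a(X)&=\sum_{j=1}^m\zeta(X_j)P_{3m+j}(\xi),\\
a(o)&=1.
\end{aligned}\tag{4}
$$
If $P$ is valid, then $a$ is Boolean on $H^m$ and describes an accepting computation on some input $z$. Conversely, an accepted $z$ yields a valid $P$ in polynomial time: interpolate its computation, then divide the first two left sides successively by the polynomials $\zeta(\xi_j)$.

For a given $\xi$, condition (4) involves $P$ at a list $T_\xi$ of five points. The equations have degree at most $3\Delta$. By the Schwartz–Zippel lemma, an invalid $P$ violates (4) for at least half of all $\xi$.

**Table and views.** The table $\pi_P$ has one block $E(P(\xi))$ for each $\xi\in\mathbb F^{3m}$.

Fix distinct $e_0,\dots,e_k\in\mathbb F$. Given a list $T$ of $j\le k$ points and a point $r$, let $\Gamma$ be the curve of degree at most $j$ that passes through $T$ at $e_1,\dots,e_j$ and through $r$ at $e_0$. The view $Q(T,r)$ lists the blocks at $\Gamma(e)$ for all $e\notin\{e_1,\dots,e_k\}$. For each such $e$, the point $\Gamma(e)$ is uniform when $r$ is uniform.

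On $\pi_P$, this view lies in the code $D_j$ of blockwise encodings of univariate maps of degree at most $j\Delta$. Evaluating that map at $e_1,\dots,e_j$ gives the values of $P$ on $T$.

The code $D_j$ can be decoded from a $\delta$ fraction of errors. Decoding each block leaves at most a quarter of the symbols wrong. Since $q-k>2k\Delta$, Reed–Solomon decoding corrects them. Membership, decoding and evaluation all have circuits of size $(\log n)^{O(1)}$.

**Tests.** We use three tests.

1. For a random line, its blocks must encode a univariate map of degree at most $\Delta$.
2. For random $\xi,r$, the view $Q(T_\xi,r)$ must lie in $D_5$ and give values that satisfy (4).
3. For random $i,r$, let $T$ be the single point at which $P_0$ records the input $c_i$. The view $Q(T,r)$ must lie in $D_1$ and give the value $x_i$ for that input.

Each instance of test 1 or 2 asks that a view lie in a nonempty set recognized by a circuit of size $(\log n)^{O(1)}$. (The value $\omega(\xi)$ is hardwired.) Each instance of test 3 has two such sets $S_0,S_1$, one for each value of $x_i$.

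Apply an assignment tester to each set, with fresh auxiliary variables. Add the literal "$x_i\ne b$" to every clause for $S_b$. Give each test total weight $1/3$, divided equally among its sets and then among the clauses for each set. This defines $\Psi$.

Every valid $P$ defines an honest pair. Its input $z$ is read from $a$, its table is $\pi_P$, and its auxiliary variables are computed from the views by the prover circuits. This gives (P1).

**Repair.** A table bit or a bit of $z$ depends on $P$ at one point. An auxiliary bit depends on the restriction of $P$ to a line or a test curve. That restriction has degree at most $5\Delta$, so it is determined by $P$ at $k$ points. In every case, the bit is computed from $P$ on a fixed list $T$ of at most $k$ points, by a circuit of size $(\log n)^{O(1)}$. The views $Q(T,r)$, over all $r$, give (P3).

**Soundness.** Suppose $(x,u')$ violates weight at most $\beta$, and let $\pi'=\pi(u')$. In each test, the expected distance of the view from the required set is $O(\beta)$.

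Decode every block of $\pi'$ to a nearest codeword of $E$, obtaining a vector-valued function $f$. Test 1 gives $\operatorname{dist}(\pi',E\circ f)=O(\beta)$. Since $E$ has constant distance, it also shows that $f$ on a random line has expected distance $O(\beta)$ from the maps of degree at most $\Delta$. The low-degree test gives a map $P$ of degree at most $\Delta$ with $\operatorname{dist}(\pi',\pi_P)=O(\beta)$.

Views sample the table uniformly. So in tests 2 and 3, the views of $\pi_P$ also have expected distance $O(\beta)$ from the required sets. These views lie in $D_5$ or $D_1$, the required sets are subsets of the same codes, and these codes have distance greater than $\delta$. Hence $\pi_P$ fails each test with probability $O(\beta)$. For small $\beta$, test 2 shows that $P$ is valid. Test 3 then shows that $\operatorname{dist}(x,c)=O(\beta)$. $\square$

## 6. The witness amplifier

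**Lemma 7.** Let $V$ have a repairable proof system whose tasks have $(\kappa',L')$-evaluators, where $\kappa'\le\delta$ and $L'\ge1$. Put
$$
\kappa=\kappa'/A^5,\qquad G=A^{10}L'/\kappa,\qquad L=A^4G.
$$
For every integer $R\ge1$, there is an $L$-admissible gadget with:

- a *statement* input $x\in\{0,1\}^p$, with load at most $L/(2p)$ on each bit;
- a *seed* input $z^0=(c^0,y^0)$, with total load at most $A^{-R}$;
- a *flag* output of capacity $1$;
- a *witness* output $z=(c,y)$, with capacity $1/|z|$ at each bit.

In every stable profile it has the following properties.

**(i)** If the flag is $1$, then $V(z)=1$ and $\operatorname{dist}(x,c)\le\delta$.

**(ii)** Call $x$ *clean* if no accepted $(c',y')$ has $\kappa<\operatorname{dist}(x,c')\le\delta$. If $x$ is clean, $V(z^0)=1$ and $\operatorname{dist}(x,c^0)\le\kappa$, then the flag is $1$.

The construction takes time polynomial in $R$, $\log A$, and the sizes of the proof system and the evaluators.

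*Proof.* We build a repair gadget, then a single stage, and then a chain of stages.

### Step 1: repair gadgets

Fix a literal $\ell$ on $(z,u)$ and a number $w>0$. Suppose $\neg\ell$ has $r$ views. Attach an evaluator to each view, rescaled by $2A^2w/r$. Feed their outputs into a threshold gate of scale $w$.

This *repair gadget* has $N$ inputs and output capacity $w$. Since the views sample the table uniformly, the load on each input is at most
$$
2A^2L'w/N\le A^3L'w/N. \tag{5}
$$
Suppose the input is within $\kappa'/(2A^2)$ of the table of an honest pair. By Markov's inequality, all but a $1/(2A^2)$ fraction of the views have error at most $\kappa'$. The gadget therefore outputs the value of $\ell$ in that honest pair.

### Step 2: one stage

A stage has a unit, called a *cell*, for every clause of $\Psi$ and every variable of $u$. State $0$ of a cell is called *blank*. The other states are labelled by literals: those of the clause for a clause cell, and $v,\neg v$ for the cell of a variable $v$. Inconsistent labels will conflict, as in [FGLSS96].

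Each cell has a *mass* $\mu$, which is also its scale. The mass of a clause is its weight. The mass of a variable is the sum of the clause weights over its occurrences, plus $1/N$ if it is a table variable. Variables of mass zero are omitted. The total mass is at most $6$.

The stage has the following terms and additional units.

1. **Blank costs.** A cell of mass $\mu$ has private cost $A\mu$ on its blank state.

2. **Guidance.** Each label of a cell of mass $\mu$ receives a wire of weight $A^2\mu$ from its own *guidance input*. These wires have total weight at most $24A^2\le A^3$.

3. **Consistency.** Let $\ell$ be a label of a clause cell of mass $\mu$. If $\ell$ is a literal on a variable $v$ of $u$, it has a conflict of weight $AG\mu$ with the label $\neg\ell$ of cell $v$. If $\ell$ is a literal on $x_i$, it receives a wire of weight $AG\mu$ that is active exactly when $\ell$ is false. This wire comes from $x_i$ directly or through a NOT gate of scale $AG\mu$.

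4. **Switch.** This is a binary unit of scale $\kappa G$. State $0$ is called *on* and state $1$ is called *off*. The off state has private cost $A\kappa G$. The on state has a conflict of weight $G\mu$ with the blank state of each cell of mass $\mu$.

5. **Readers.** Each table variable $v$ has a binary *reader* of scale $t=A^7L'/N$, with private cost $At$ on state $0$. Its state $1$ receives a wire of weight $A^2t$ from the switch, and has a conflict of weight $A^2t$ with the label $\neg v$ of cell $v$.

The analysis of a NOR gate applies to a reader. It is in state $1$ exactly when the switch is on and cell $v$ is not in state $\neg v$.

**Claim A.** If the switch is on, then there is an honest pair $(z,u)$ such that the readers are within $\kappa'/(2A^2)$ of $\pi(u)$, and $\operatorname{dist}(x,c)\le\delta$.

*Proof.* Let $\beta$ be the total mass of the blank cells. Stability of the switch gives $G\beta\le\frac A4(A+1)\kappa G$, so $\beta\le A^2\kappa$.

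A nonblank clause cell could become blank at cost $(A+G)\mu$. It therefore pays at most $\frac A4(A+G+1)\mu<AG\mu$, so it pays no consistency term.

Set $u'_v=0$ if cell $v$ is in state $\neg v$, and $u'_v=1$ otherwise. The readers display $\pi(u')$. If $(x,u')$ violates a clause, then either its cell is blank, or its chosen literal belongs to a variable whose cell is blank. By the definition of the masses, the violated weight is at most $\beta$.

Now apply (P2). For $A\ge2K$, we have $K\beta\le K\kappa'/A^3\le\kappa'/(2A^2)\le\delta$. $\square$

Say that the guidance *describes* an honest pair $(z,u)$ if the active guidance wires are exactly those into labels that are false under $(c,u)$, with $c$ substituted for $x$.

**Claim B.** If the guidance describes an honest pair with $\operatorname{dist}(x,c)\le\kappa$, then the switch is on.

*Proof.* Suppose the switch is off. Then all readers are in state $0$, and being blank costs a cell exactly $A\mu$. A false label costs at least $A^2\mu>\frac A4(A+1)\mu$. So every label in use is true under $(c,u)$.

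It follows that no true label conflicts with a state in use. A true label therefore costs zero, unless it is a literal on some $x_i\ne c_i$. Every cell has a true label, since $\Psi(c,u)$ is true. A cell with a label of cost zero is not blank, since $A\mu>\frac A4\mu$.

Thus only clauses involving some $x_i\ne c_i$ can be blank. Their total mass is at most $\operatorname{dist}(x,c)\le\kappa$. The switch pays $A\kappa G$, and would pay at most $\kappa G$ if it were on. This contradicts (1). $\square$

### Step 3: the chain

Take $J$ stages, and rescale stage $j$ by $A^{j-J}$. All stages read the same statement $x$.

The guidance of stage $1$ is computed from the seed by an ordinary circuit, using (P1) and Lemma 4. Let $s$ be the size of this circuit. Output capacity $A^{4-J}$ suffices. With $J=R+3s+7$, the seed load is then at most $A^{-R}$.

Each guidance input of stage $j+1$ is the output of a repair gadget on the readers of stage $j$. For a wire into label $\ell$, use the repair gadget for $\neg\ell$, with $c$ substituted for $x$, and with capacity equal to the weight of the wire. Measured at the scale of stage $j$, these capacities sum to at most $A^4$. By (5), the load on each reader is at most $A^7L'/N$, which is its scale.

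The flag is a NOT gate of scale $1$ on the last switch. The witness bits are the outputs of repair gadgets of capacity $1/|z|$ on the last readers. By (5), these load each reader by at most $A^3L'/N$.

**Correctness.** Property (i) follows from Claim A for the last stage, together with Step 1.

For (ii), Claim B shows that the first switch is on. Suppose switch $j$ is on. By Claim A and Step 1, the guidance of stage $j+1$ describes an honest pair with $\operatorname{dist}(x,c)\le\delta$. Since $x$ is clean, this distance is at most $\kappa$. By Claim B, switch $j+1$ is on. By induction, the flag is $1$. Different stages may hold different witnesses, which does not affect the argument.

**Loads and admissibility.** A stage of scale $1$ loads each $x_i$ by at most $A^3G/p$. The sum over all stages is at most $2A^3G/p\le L/(2p)$.

The remaining bounds are measured at the scale of the stage. The load on a switch is at most $A^9L'+A^2\le A^{10}L'=\kappa G$. Cells have no outgoing wires, and we have checked the readers. This gives (S1).

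A reader conflict has weight $A^9L'/N$, which is at most $G$ times the mass of its cell. So the terms at a cell have total weight at most
$$
(A+4A^2+4AG+2G)\mu\le L\mu.
$$
The terms at a switch have total weight at most $(A+1)\kappa G+6G\le L\kappa G$. All other units are gates, readers, or units of $L'$-admissible evaluators. This gives (S2).

Property (S3) holds by construction. The conflicts of a stage form disjoint stars. One is centered at the on state of the switch, and the others are centered at labels of variable cells. No star contains two states of one unit. A wire within a stage starts at the off state of the switch or at a NOT gate, and these have no conflicts. This gives (S4). $\blacksquare$

## 7. Composition

**Lemma 8.** There are $\kappa=A^{-O(1)}$ and $L=A^{O(1)}$, with absolute constants in the exponents, such that every circuit $V$ has an amplifier with the properties listed in Lemma 7. It can be constructed in time polynomial in $|V|$, $R$ and $\log A$.

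*Proof.* We first show that amplifiers give evaluators. Given a task $(D,f)$ of size $s$, let $V(c)$ accept exactly when $c\in D$ and $f(c)=1$. Take an amplifier for $V$ with $R=4s+3$. Use the input $x$ as its statement. Compute its seed by applying the decoder to $x$, through Lemma 4. This adds load at most $A^{-s}\le1/p$ on each input bit.

Suppose $x$ is within $\kappa$ of $c\in D$. Then the seed is $c$. Moreover, $c$ is the only codeword within $\delta$ of $x$, so $x$ is clean. By (i) and (ii), the flag equals $f(c)$. We have obtained a $(\kappa,L)$-evaluator.

Now apply Lemma 7 four times.

1. The parity task of Lemma 5 has a $(\delta,A^{O(1)})$-evaluator by Lemma 4, since $\delta<1/2$. Lemmas 5 and 7 therefore give evaluators for all tasks of size $s$, in time $2^{2^{O(s)}}(\log A)^{O(1)}$.
2. Use these evaluators with Lemmas 6 and 7 to obtain a second family of evaluators.
3. Use the second family in the same way to obtain a third.
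4. Use the third family with Lemmas 6 and 7 to obtain the amplifier for $V$.

Each application replaces $(\kappa',L')$ by $(\kappa'/A^5,\ A^{19}L'/\kappa')$. After four applications, $1/\kappa$ and $L$ are still $A^{O(1)}$.

Let $n=|V|$. Going down from the final amplifier, the tasks have sizes
$$
(\log n)^{O(1)},\qquad(\log\log n)^{O(1)},\qquad(\log\log\log n)^{O(1)}.
$$
The doubly exponential construction is used only on the last of these, and
$$
2^{2^{(\log\log\log n)^{O(1)}}}=n^{o(1)}.
$$
Each of the other three levels has polynomial overhead, including the bit lengths of the weights. $\square$

## 8. Proof of Theorem 3

We reduce from the following standard form of local search. The input consists of circuits
$$
\operatorname{val}:\{0,1\}^n\to\{0,\dots,2^m-1\},\qquad\operatorname{next}:\{0,1\}^n\to\{0,1\}^n.
$$
The goal is to find $y$ with $\operatorname{val}(\operatorname{next}(y))\le\operatorname{val}(y)$. This problem is PLS-hard: it contains the FLIP problem of [JPY88], with $\operatorname{next}$ returning a best neighbor.

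**Construction.** Let $V(c,y)$ accept when $c=E(\tau)$ for an $m$-bit integer $\tau$ and $\operatorname{val}(y)\ge\tau$. Take $m$ amplifiers for $V$ from Lemma 8. Write $b_i$ for the flag of amplifier $i$, and $y_i$ for the $y$-part of its witness.

The statement of amplifier $i$ is $E(\tau_i)$, where
$$
\tau_i=\sum_{j<i}b_j2^{m-j}+2^{m-i}.
$$
It is computed from the earlier flags by an ordinary circuit. Every statement is an exact codeword, so it is clean.

Let $y^*=y_i$ for the largest $i$ with $b_i=1$, and let $y^*=0^n$ if all flags are $0$. One further ordinary circuit reads all flags and witnesses. It supplies the seed $(E(\tau_i),\operatorname{next}(y^*))$ to each amplifier $i$.

**Scales.** Let $s$ bound the sizes of these ordinary circuits. It does not depend on $R$. Put $W=2mLA^{3s+3}$, and rescale amplifier $i$ by $w_i=W^{m-i}$.

Implement the statement circuit of amplifier $i$ with output capacity $Lw_i$. By Lemma 4, the statement circuits together load flag $j<m$ by at most
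$$
mA^{3s+3}Lw_{j+1}=w_j/2.
$$
Implement the seed circuit with output capacity $A^{-R}w_1$. Its total input load is at most $A^{3s+3-R}w_1$. A polynomially large $R$ makes this at most $1/(2|z|)$, where $|z|$ is the input length of $V$.

All capacities are now respected. The system is $L$-admissible with $L\le A^C$ for an absolute constant $C$, and it is constructed in polynomial time.

**Correctness.** Consider a stable profile, and let $B=\sum_jb_j2^{m-j}$.

We claim that $\operatorname{val}(y^*)\ge B$. This is trivial if $B=0$. Otherwise, the largest $i$ with $b_i=1$ has $\tau_i=B$. Since $E(\tau_i)$ is the only codeword within distance $\delta$ of the statement, property (i) gives the claim.

Suppose that $\operatorname{val}(\operatorname{next}(y^*))>\operatorname{val}(y^*)$. Then
$$
B+1\le\operatorname{val}(\operatorname{next}(y^*))\le2^m-1,
$$
so some flag is $0$. The largest $i$ with $b_i=0$ has $\tau_i=B+1$. The seed of amplifier $i$ is therefore accepted by $V$, and its first part equals the statement. Property (ii) gives $b_i=1$, a contradiction.

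Hence $y^*$, which can be read from the profile in polynomial time, solves the local search instance. $\blacksquare$
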